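\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\WW}{\mathbb W}
\newcommand{\bbP}{\mathbb P}
\newcommand{\La}{\Lambda}
\newcommand{\bV}{\mathbf V}
\newcommand{\bG}{\mathbf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\sS}{\mathscr S}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sU}{\mathsf U}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fv}{\mathfrak v}
\newcommand{\GSpin}{{\rm GSpin}}
\newcommand{\Sh}{{\rm Sh}}
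\newcommand{\Spec}{{\rm Spec}}
\newcommand{\Ver}{{\rm Ver}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}

\title[Normal crossings models]{Normal crossings models for Shimura varieties of orthogonal type and their special divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct regular $p$-adic integral models with normal crossings special fiber for GSpin Shimura varieties whose level at $p$ is determined by an arbitrary integral lattice. The levels include all discriminant kernels, at every prime, and the stabilizers of vertex lattices at odd primes together with all their principal congruence subgroups. We also show that, on a suitable modification, any finite set of special divisors forms a normal crossings divisor together with the special fiber.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{} Let $(V,Q)$ be a rational quadratic space of signature $(d-2,2)$, $d\geq 3$. Pappas and Zachos \cite{PaZa} constructed regular models over $\Z_p$, with normal crossings special fiber, for the Shimura varieties attached to $V$. They assume that $p$ is odd and that the level comes from a vertex lattice, that is, a lattice $\La$ whose discriminant module $\La^\vee/\La$ is killed by $p$. The purpose of this paper is to allow an arbitrary discriminant module and the prime $2$, and to resolve the special divisors along with the special fiber.

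Smooth models for self-dual lattices are due to Kisin \cite{Ki} and, for $p=2$, to Kim and Madapusi Pera \cite{KMP}. Madapusi Pera \cite{MP} obtained regular models for lattices of small discriminant. Yang, Zachos and Zhao \cite{YZZ} recently proved the analogue of \cite{PaZa} for Lagrangian and orthogonal Grassmannians, again at maximal parahoric level. As for special divisors, Terstiege \cite{Te} and Zhu \cite{Zhu} proved, for $p$ odd and hyperspecial level, that a single difference divisor is regular; see \cite{HZZ} for almost self-dual level. Here we need to control all intersections of such divisors at once. Our levels are in general not parahoric, and we do not use a local model for them.

\subsection{} To state the results, set $G=\GSpin(V)$, with spinor similitude $\eta$, and let $X$ be the space of oriented negative planes in $V_{\mathbb R}$. Write $\lan v,w\ran=Q(v+w)-Q(v)-Q(w)$. Let $p$ be any prime, and choose $\Z_p$-lattices $\La$, $\La'$ in $V_{\Q_p}$ with
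\begin{equation}\label{hyp}
Q(\La)\subset\Z_p,\qquad \La+p\La^\vee\subset\La'\subset\La^\vee,\qquad pQ(\La'^\vee)\subset \Z_p .
\end{equation}
The last condition is automatic if $p$ is odd or if $\La'=\La^\vee$. We take
\[
K_p=\{g\in G(\Q_p)\ |\ gvg^{-1}-v\in\La\ \hbox{for all}\ v\in\La',\ \ \eta(g)\in\Z_p^\times\}.
\]
These groups include the following.
\begin{itemize}
\item[i)] The discriminant kernel of any integral lattice, for any $p$: take $\La'=\La^\vee$.
\item[ii)] The stabilizer of a vertex lattice $L$, for $p$ odd: take $\La=\La'=L$. This is the level of \cite{PaZa}.
\item[iii)] The subgroup of (ii) that acts trivially on $L/p^nL$: take $(\La,\La')=(p^aL,p^{-a}L)$ if $n=2a$, and $(p^{a+1}L^\vee,p^{-a}L^\vee)$ if $n=2a+1$.
\end{itemize}
Let $K=K_pK^p$, with $K^p\subset G(\mathbb A_f^p)$ sufficiently small. The Kuga-Satake construction gives, by normalization, a flat $\Z_p$-model $\sS_K$ of $\Sh_K(G,X)_{\Q_p}$; see \S\ref{global}.

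\begin{thm}\label{main1}
There are projective birational morphisms $\sS_K^{\rm reg}\to\sS_K$, which are isomorphisms over $\Q_p$, such that:
\begin{itemize}
\item[a)] $\sS_K^{\rm reg}$ is regular and flat over $\Z_p$, and its special fiber is a divisor with normal crossings, possibly non-reduced.
\item[b)] For varying $K^p$, these schemes form a tower with finite \'etale transition maps, to which the action of $G(\mathbb A_f^p)$ extends.
\item[c)] For every dvr $O$ of mixed characteristic over $\Z_p$, each $O[1/p]$-point of $\varprojlim_{K^p}\sS_K^{\rm reg}$ extends uniquely to an $O$-point.
\end{itemize}
\end{thm}

A \emph{special divisor} is an irreducible component of a Hecke translate of the Shimura subvariety given by $v^\perp$, for some $v\in V$ with $Q(v)>0$.

\begin{thm}\label{main2}
Let $\mathscr Z\subset \Sh_K(G,X)_{\Q_p}$ be a finite union of special divisors. There is a projective birational morphism $\sS^{\rm reg}_{K,\mathscr Z}\to \sS_K$ with regular source, such that the special fiber and the closure of the inverse image of $\mathscr Z$ together form a divisor with normal crossings. Over $\Q_p$, it is an isomorphism away from finitely many special divisors.
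\end{thm}

A modification of the generic fiber is unavoidable here, since $\mathscr Z$ need not have normal crossings. Unlike \cite{PaZa}, we give no bound on the multiplicities. We also do not treat arbitrary compact open subgroups. In particular, general parahoric subgroups and full stabilizers of non-vertex lattices are not covered.

\subsection{} The proof goes as follows. As in \cite{MP}, we realize $\Sh_K(G,X)$ as an intersection of special divisors in a larger Shimura variety. We take the larger one to have vertex level, so that its local structure is given by the equation of \cite{Za}, \cite{PaZa}. We derive this equation again, also for $p=2$, from an explicit element of a Clifford algebra.

Over each completed local ring we then construct two one-dimensional formal groups, with maps $\cF_0\to\cF_1\to\cF_0$. The special divisors are the zero loci of points of these groups, and the points depend additively on the special endomorphism. This is modeled on Artin's use of the formal Brauer group of a K3 surface \cite{Ar}, and the construction is a variant of Zink's \cite[Theorem 81]{Zi}.

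The main step, in \S\ref{sres}, makes all these points monomial along a given valuation, in order of decreasing size. Every cancellation that occurs supplies a new regular parameter. The basic mechanism is the Moore determinant, as in Drinfeld's proof of the regularity of level structures \cite{Dr}; supersingular points need a separate argument. The model $\sS_K^{\rm reg}$ is finally obtained from a boundary stratum of the resulting log regular scheme.

\section{Preliminaries: lattices and spinors}

We set $\F=\bar\F_p$ and $W=W(\F)$. Frobenius is denoted by $\sigma$ and Verschiebung by $\Ver$.

\subsection{An ambient lattice}

\begin{lemma}\label{embed}
There are a positive definite rational quadratic space $V^\perp$ and a lattice $\La_0\subset \bV_{\Q_p}$, where $\bV=V\oplus V^\perp$, with the following properties.
\begin{itemize}
\item[a)] $\La_0$ is an orthogonal sum $(U_0,Q)\oplus (U_1,pQ)$, where $U_0$, $U_1$ are self-dual, non-split, and of even rank at least $4$.
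\item[b)] Let $\bG=\GSpin(\bV)$, and let $\mathbf K_p\subset\bG(\Q_p)$ consist of the elements with unit similitude that preserve $\La_0$. Then $\mathbf K_p\cap G(\Q_p)=K_p$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $L_0=\La$, $L_1=\La'^\vee$. Then $pL_1\subset L_0\subset L_1$ and $\lan L_0,L_1\ran\subset\Z_p$. Choose a basis of $L_1$ adapted to $L_0$, and let $\beta$ be the upper triangular bilinear form with $\beta(v,v)=Q(v)$. By (\ref{hyp}), $\beta$ is integral on $L_0\times L_1$ and on $L_1\times L_0$. Embed $V_{\Q_p}$ in the hyperbolic space $V_{\Q_p}\oplus V_{\Q_p}^*$ by $v\mapsto (v,\beta(v,\cdot))$. The lattice $L_0\oplus L_1^*$ is a sum of hyperbolic planes scaled by $1$ or $p$. It meets $V_{\Q_p}$ in $L_0$, and its dual $L_1\oplus L_0^*$ meets $V_{\Q_p}$ in $L_1$.

Add a hyperbolic plane and an unramified norm form at each of the two scales. This gives $\La_0$ as in (a), whose orthogonal projection to $V_{\Q_p}$ is $L_1^\vee=\La'$. Hence $g\in G(\Q_p)$ preserves $\La_0$ if and only if $(g-1)\La'\subset\La$. By weak approximation, the complement of $V_{\Q_p}$ comes from a positive definite rational space.
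\end{proof}

\subsection{A Clifford element}\label{clifford}
Let $\varpi^2=p$ and $\tilde\La=(U_0\oplus U_1)\otimes\Z_p[\varpi]$, and identify $\La_0$ with $U_0\oplus\varpi U_1$. Reading the index of $U_j$ modulo $2$, set
\[
\La_j=\varpi^{-j}U_j\oplus\varpi^{1-j}U_{j-1}\qquad (j\in\Z).
\]
Then $\La_{j-1}\subset\La_j$, $\La_{j-2}=p\La_j$ and $\La_j/\La_{j-1}=U_j/p$.

The Clifford algebra $C(\tilde\La)$ has an automorphism that is $-1$ on $\varpi$ and $U_1$, and $1$ on $U_0$. Let $H_j$ and $H_j^-$ be its $+1$ and $-1$ eigenspaces in $\varpi^{-j}C(\tilde\La)$. So $H_j$ is a lattice in $C(\bV_{\Q_p})$, and $H_j\cap\bV_{\Q_p}=\La_j$.

The group $\bG$ splits over $W[1/p]$. The self-dual lattice $\tilde\La$ corresponds to a point $o=(0,\ldots,0,\frac12,\ldots,\frac12)$ of a standard apartment; the two blocks of coordinates belong to $U_0$ and $U_1$. The stabilizer group scheme $\cG$ of $o$ is connected, because $\pi_1(\bG)=\Z$. We have $\cG(\Z_p)=\mathbf K_p$ and $\cG(W)=\bG(W[1/p])\cap H_{0,W}^\times$.

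For a scalar $u$ and vectors $x_j$ in $U_j$, with coefficients in any $\Z_p$-algebra, put
\[
u_j=(-1)^ju,\quad \alpha_j=u_jQ(x_j),\quad z=ux_0x_1,\quad \gamma=\varpi+z,\quad \gamma^*=\varpi-z .
\]
Then $\gamma\in H_0^-$ and
\[
E:=\gamma\gamma^*=p-\alpha_0\alpha_1 .
\]
Set $e_j=\varpi^{-j}x_j$ and $\lambda_j(v)=\varpi^ju_j\lan v,x_j\ran$. We define an endomorphism, a linear form and a vector of $\La_j$ by
\[
T_j(v)=v-\lambda_{j-1}(v)e_j,\qquad l_j=\lambda_j-\alpha_j\lambda_{j-1},\qquad n_j=\alpha_{j-1}e_j-e_{j-1}.
\]
From $z=u_jx_jx_{j-1}$ and $x_0x_1=-x_1x_0$, we find
\begin{equation}\label{cl}
v\gamma^*=\gamma^*T_j(v)-l_j(v)\varpi^{-j}x_{j-1},\qquad n_j=-\varpi^{-j}\gamma x_{j-1}.
\end{equation}
Thus $\gamma v\gamma^{-1}=T_j(v)+E^{-1}l_j(v)n_j$. We also have
\begin{equation}\label{shift}
\begin{gathered}
l_j+\alpha_jl_{j-1}=E\lambda_{j-2},\qquad n_{j-1}+\alpha_jn_j=-Ee_j,\\
T_j+n_j\lambda_{j-2}=T_{j-1}-e_jl_{j-1}.
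\end{gathered}
\end{equation}

An \emph{origin} is a triple $(u,x_0,x_1)$ over $W$, with $x_0$, $x_1$ primitive, such that each of $u$, $Q(x_0)$, $Q(x_1)$ is zero or a unit and at least one is zero. At an origin, $E=p$.

\begin{lemma}\label{cosets}
Let $b\in\bG(W[1/p])\cap H_{0,W}$ with $\eta(b)\in pW^\times$. Then $b$ is $\sigma$-conjugate under $\cG(W)$ to $g\sigma(\gamma)$, where $\gamma$ is taken at an origin and $g\in \GSpin(\tilde\La_W)\cap H^-_{0,W}$.
\end{lemma}

\begin{proof}
By the Bruhat decomposition, the $\cG(W)$-double coset of $b$ is determined by a point $o+\nu$ in the orbit of $o$, modulo the Weyl group of $\cG$. The latter is a product of two Weyl groups of type $D$. The weights of the spin representation show that $b\in H_{0,W}$ forces $\sum|\nu_i|\leq1$. Hence $\nu$ is zero, or has a single entry $\pm1$, or has one entry $\pm\frac12$ in each block. This leaves at most four double cosets.

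Let $g_0$ be the product of a vector in $U_0$ and a vector in $U_1$, both of unit norm. The elements $g_0\gamma$ satisfy the hypotheses and represent four different double cosets. Indeed, if $u=0$ then $\gamma\equiv0$ modulo $\varpi$. If $u$ is a unit, then $Q(x_j)=0$ if and only if $\gamma$ modulo $\varpi$ annihilates a non-zero vector of $U_j\otimes\F$. The lemma follows.
\end{proof}

\section{Equations for the ambient model}

\subsection{Results that we use}\label{facts}
Choose a sufficiently small level for $\bG$ away from $p$, and a stable lattice in $C(\bV)$ that gives $H_0$ at $p$. Let $\sS$ be the normalization of the closure of the Shimura variety for $\bG$, of level $\mathbf K_p$ at $p$, in the corresponding Siegel moduli scheme over $\Z_p$. It carries a chain of isogenous abelian schemes $\cA_j$, with $p$-adic Tate modules $H_j$. We use covariant Dieudonn\'e theory and the following results, which hold for all $p$.

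\smallskip
A) (\cite[Theorem 4.5.2, \S4.9]{PR}) The scheme $\sS$ carries a $\cG$-shtuka, which defines Kottwitz-Rapoport and Newton stratifications. For ${\bf x}\in\sS(\F)$, the Dieudonn\'e module of $\cA_{0,\bf x}$ is $(H_{0,W},b\sigma)$, with $b$ as in Lemma \ref{cosets}. The completion of $\sS$ at $\bf x$ represents the completion of the integral local Shimura variety for $(\cG,b)$ at its base point. In particular, a lift of $\cA_{0,\bf x}[p^\infty]$ to a dvr finite over $W$ comes from this completion if its Breuil-Kisin module has a $\cG$-structure which lifts the given one and has the type of the Shimura cocharacter.

\smallskip
B) (\cite{La1}, \cite{La2}) Over a complete noetherian local ring $B$ with residue field $\F$, $p$-divisible groups are equivalent to Dieudonn\'e displays, that is, to windows over the Zink ring $\WW(B)=W\oplus\hat W(\fm_B)$. Along a square zero thickening of Artinian rings, windows and their morphisms lift uniquely to the relative frame, and deformations correspond to lifts of the Hodge filtration. Over a dvr finite over $W$, the display is the base change of the Breuil-Kisin window.

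\smallskip
C) (\cite[\S\S4.3--4.5]{AGHM}, \cite{MP2}, \cite[Appendix A]{KMP}) A quasi-endomorphism of $\cA_0$ is \emph{special} if its realizations lie in those of $\bV$. This condition is open and closed, and $a\circ a=Q(a)$ defines a positive definite form. The special homomorphisms $\cA_0\to\cA_j$ with bounded $Q$ are represented by a finite unramified $\sS$-scheme. At a supersingular point, the special quasi-endomorphisms form a space of dimension $\dim\bV$.

\smallskip
The references for (C) use a self-dual lattice. To apply them, embed $\La_0$ in one. Over a finite cover of $\sS$, the larger Kuga-Satake scheme is isogenous to a power of $\cA_0$, and our special quasi-endomorphisms are those orthogonal to the complement of $\bV$.

\subsection{The universal display}\label{display}
Fix an origin and an element $g$ as in Lemma \ref{cosets}. Let $\fS=W[\![\zeta_1,\zeta_2,\ldots]\!]$ be the completion at this origin of the space of triples $(u,x_0,x_1)$ in which one unit coordinate of each $x_j$ is held constant. Here the $\zeta_i$ are the remaining affine coordinates, centered at the origin. Set $\sigma(\zeta_i)=\zeta_i^p$ and $\fa=(\zeta_i)_i$. The ring $R=\fS/(E)$ is regular, and the $\zeta_i$ form a regular system of parameters. We map $\fS$ to $\WW(R)$ by $\zeta_i\mapsto[\zeta_i]$.

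Write $\theta(m)=g\sigma(m)$ for spinors and $\theta(v)=g\sigma(v)g^{-1}$ for vectors. The formulas
\begin{equation}\label{window}
{\rm Fil}=\gamma^*(H_j^-\otimes\fS)\subset H_j\otimes \fS,\qquad F_1(\gamma^*m)=\theta(m),\qquad F(m)=\theta(\gamma m)
\end{equation}
define a window. It has a normal decomposition because $\gamma\gamma^*=E$ and the ranks of $\gamma$ and $\gamma^*$ at the closed point are complementary. Base change gives a Dieudonn\'e display over $R$.

\begin{prop}\label{universal}
The non-regular locus of $\sS$ is finite. Let $\sY$ be the blow-up of $\sS$ at this reduced set. For every ${\bf y}\in\sY(\F)$, there are an origin, an element $g$ and an isomorphism $\hat{\mathcal O}_{\sY_W,\bf y}\simeq R$ under which the display of $\cA_j[p^\infty]$ is given by {\rm(\ref{window})}, compatibly with $\cG$-structures.
\end{prop}

\begin{proof}
Apply Lemma \ref{cosets} at ${\bf x}\in\sS(\F)$. If $u$ is a unit at the origin, set $R'=R$. Otherwise, replace $\fS$ by the completion at the vertex of the cone of tensors $z\in U_0\otimes U_1$ of rank at most one, with $\sigma$ raising the coordinates to the $p$-th power, and let $R'$ be its quotient by $E$. In this second case, $R'$ is Cohen-Macaulay and is singular exactly at its closed point. In both cases $R'$ is normal of dimension $\dim\sS$, and (\ref{window}) defines a deformation of $\cA_{0,\bf x}[p^\infty]$ over $R'$.

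The map from $\Spec(R')$ to the universal deformation space is a closed immersion. Indeed, along a tangent vector $z+\varepsilon z_1$ the window over the relative frame is constant, since $\sigma[\varepsilon]=0$. The Hodge filtration is constant only if $(\varpi+z)z_1\equiv0$ modulo $p$, and the coefficient of $\varpi$ then gives $z_1=0$.

Next, send the coordinates of $\fS$ to positive powers of a variable $Z$, respecting the equations of the cone. For general exponents, this gives a $\sigma$-equivariant map to $W[\![Z]\!]$, and a point of $R'$ with values in a dvr finite over $W$ with uniformizer $Z$. Such points are Zariski dense: expand a non-zero element of $R'$ in monomials with Teichm\"uller coefficients, and choose the exponents so that a single monomial has least degree.

At these points, the Breuil-Kisin window is given by (\ref{window}). The map $g\gamma$, from the smooth scheme of triples with $E$ invertible to $\bG$, takes $W$-points to $\cG(W)$. It therefore extends to $\cG$ by \cite[1.7]{BT}. By (\ref{cl}), $\gamma$ modifies $\bV$ along an isotropic line, with a simple pole, and it has similitude $E$. So (A) applies, and $\Spec(R')$ lies in the image of $\Spec(\hat{\mathcal O}_{\sS_W,\bf x})$. This image is irreducible of the same dimension, with normalization $\Spec(\hat{\mathcal O}_{\sS_W,\bf x})$. Hence $\hat{\mathcal O}_{\sS_W,\bf x}=R'$. The isogenies and the Frobenius invariant tensors agree with ours, because they do so at $\bf x$ and are rigid.

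The blow-up of the cone case is covered by the rings $R$ at origins with $u=0$; note that $p\in(u^2)$ there. The argument above also shows that the display (\ref{window}) over such an $R$ is induced by a map $R'\to R$. This agrees with the tautological map modulo $u^2$. Indeed, $[u]\Ver(\cdot)=0$ in $W(R/u^2)$, so the two displays coincide over $R/u^2$. Hence the map differs from the tautological one by an automorphism of $R$, and again identifies $R$ with the completed local ring of the blow-up at the same point.
\end{proof}

\section{Special divisors and formal groups}

In this section and the next we fix $\bf y$, and denote the maximal ideal of $R$ by $\fm$.

\subsection{The formal groups}
Let $\Phi(v)=\theta(\gamma v\gamma^{-1})$ be the Frobenius of $\bV\otimes W[1/p]$ at the origin, and let $N_j$ be the $\Z_p$-module of its invariants in $\La_{j,W}$. Then $N_{j-1}\subset N_j$ and $N_{j-2}=pN_j$.

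In $W(R)$ we have $E=\Ver(\epsilon)$, with $\epsilon$ a unit. For a quotient $B$ of $R$, the kernel of $\WW(B)\to B$ is $\Ver(\epsilon\WW(B))$. Consider the additive endomorphism
\[
d_j(v,c)=\bigl(v-\theta T_jv-c\,\theta n_j,\ \ l_j(v)-\Ver(\epsilon c)\bigr)
\]
of $(\La_j\oplus\Z_p)\otimes\WW(B)$. For $B=\F$ its kernel is $N_j$, since $n_j$ is primitive.

For a nilpotent $R$-algebra $\cN$ killed by a power of $\fm$, let $\cF_j(\cN)$ be the cokernel of $d_j$ on $(\La_j\oplus\Z_p)\otimes\hat W(\cN)$. Since $\sigma$ is locally nilpotent on $\hat W(\cN)$, we can eliminate $v$. So $\cF_j(\cN)$ is the cokernel on $\hat W(\cN)$ of
\[
P_j(c)=\Ver(\epsilon c)-\sum_{k\geq1}\varrho_k\sigma^{k-1}(c),\qquad \varrho_k=l_j\bigl((\theta T_j)^{k-1}\theta n_j\bigr).
\]
Every element of $\hat W(\cN)$ is uniquely of the form $[Z]+P_j(c)$. By d\'evissage it suffices to see this when $\cN^2=\fm\cN=0$. Then $\sigma=0$ on $\hat W(\cN)=\bigoplus\cN$, and we use descending induction on the last non-zero component. Thus $\cF_j$ is a one-dimensional formal group over $R$, with coordinate $Z$. The snake lemma gives a $\Z_p$-linear map
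\[
\phi_j:N_j\to\cF_j(\fm).
\]

By (\ref{shift}), the maps
\[
(v,c)\mapsto\bigl(v,\sigma(\lambda_{j-2}v)-\sigma(\alpha_j)c\bigr),\qquad (v,\xi)\mapsto\bigl(v+\theta(\xi e_j),-\alpha_j\xi\bigr),
\]
on the source and the target respectively, intertwine $d_{j-1}$ and $d_j$. We obtain homomorphisms
\[
f_j:\cF_{j-1}\to\cF_j,\qquad f_j\circ\phi_{j-1}=\phi_j|_{N_{j-1}}.
\]
Everything is periodic: $\cF_{j+2}=\cF_j$, $f_{j+2}=f_j$ and $\phi_{j+2}(a)=\phi_j(pa)$.

\begin{prop}\label{locus}
An element $a\in N_j$ lifts to a homomorphism $\cA_0[p^\infty]\to\cA_j[p^\infty]$ over an Artinian quotient $B$ of $R$ if and only if $\phi_j(a)=0$ in $B$.
\end{prop}

\begin{proof}
There is a lift $(v,c)$ of $a$ with $d_j(v,c)=(0,[\phi_j(a)])$. Suppose $\phi_j(a)=0$, so that $l_j(v)=\Ver(\epsilon c)$. By (\ref{cl}), left multiplication by $v$ preserves the filtrations, and
\[
F_1(v\gamma^*m)=\theta(T_j(v)m)+c\,\theta(n_jm)=vF_1(\gamma^*m).
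\]
So $v$ is a morphism of displays.

For the converse, we may assume by induction on the length of $B$ that $\fm\phi_j(a)=0$ in $B$. The same calculation shows that $v$ is the unique lift of $a$ over the relative frame of $B\to B/(\phi_j(a))$. If $a$ lifts to $B$, then $v$ preserves the Hodge filtrations. So $\gamma v\gamma^*=\phi_j(a)n_j$ vanishes over $B$, and $\phi_j(a)=0$.
\end{proof}

\subsection{Leading terms}\label{leading}
Fix $j$. Let $\sU$ be the quadratic space over $\F_p$ of $\theta$-invariants in $(\La_j/\La_{j-1})\otimes\F=U_j\otimes\F$. Modulo $\varpi$, the element $g$ is odd in each of the two Clifford algebras. It therefore interchanges the two families of Lagrangians in $U_j\otimes\F$. As $U_j$ is non-split, $\sU$ is split.

Let $x$ be the image of $x_j$ in $\sU\otimes\fS/p$. On this module $\theta$ acts by $v\mapsto v^{(p)}$. Put
\[
b_0=Q(x),\qquad b_k=\lan x,x^{(p^k)}\ran\quad(k\geq1).
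\]
We regard a non-unit of $\fS/p$ as an element of $R$, well defined modulo $p\fm$, by lifting it to $\fa$. For $b_0$ we take the lift $Q(x_j)$, which divides $p$. Set
\[
\fv=(b_0,b_1,\ldots),\qquad \fh_{j,k}=u\cdot(b_0,\ldots,b_k),\qquad \fh_j=u\fv,
\]
and $\fh_{j,-1}=0$. A bar will denote the value at the closed point.

\begin{prop}\label{coeff}
Let $f_{j,k}$ be the coefficient of $Z^{p^k}$ in $f_j(Z)$. Modulo $\fh_{j,k-1}$, the coefficients of degree less than $p^k$ vanish, and $f_{j,k}$ is a unit multiple of $ub_k$.
\end{prop}

\begin{proof}
The map $-f_j$ is induced by $\Pi=\alpha_j+\sum_{k\geq1}\beta_k\sigma^k$, where $\beta_k=l_j((\theta T_j)^{k-1}\theta e_j)$. This settles $k=0$. Let $k\geq1$. The image of $T_j-1$ lies in the line of $e_j$, and $l_j(\La_{j-1})\subset\alpha_jR$. Hence, in $R/\fh_{j,k-1}$,
\begin{equation}\label{rho}
\beta_k=u_jb_k,\qquad \varrho_k=\alpha_{j-1}^{p^k}u_jb_k,\qquad \beta_i=\varrho_i=0\quad(i<k).
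\end{equation}
Work over this $\F_p$-algebra and modulo $Z^{p^k+1}$. As Witt vectors, $\alpha_j=\Ver(\alpha')$ and $\epsilon=1-\alpha'\sigma(\alpha_{j-1})$. For $i<k$ we have $\beta_i=\Ver(\beta_i')$ and $\varrho_i=\Ver(\varrho'_i)$. Solve
\[
\epsilon c-\sum_{i<k}\varrho_i'\sigma^i(c)=\alpha'[Z^p]+\sum_{i<k}\beta_i'[Z^{p^{i+1}}].
\]
Then $c\equiv\epsilon^{-1}\alpha'[Z^p]$ modulo $[Z^{p^2}]$, and
\[
\Pi[Z]-P_j(c)=\bigl(\beta_k+\varrho_k\sigma^{k-1}(\alpha'/\epsilon)\bigr)[Z^{p^k}]=[u_jb_k\epsilon_0^{-p^{k-1}}Z^{p^k}],
\]
where $\epsilon_0$ is the zeroth component of $\epsilon$.
\end{proof}

\begin{prop}\label{chi}
For $a\in N_j$ there are $v\in\sU\otimes\fS/p$ and $t\in\fS/p$ such that $\bar v$ is the class of $a$ modulo $\La_{j-1,W}$,
\begin{equation}\label{AS}
v=(v+tx)^{(p)},
\end{equation}
and $\chi=\lan v,x\ran+tQ(x)$ satisfies
\[
\phi_j(a)/u_j\equiv\chi \mod \fm^2\cap\fm\fv .
\]
If $u\in\fm$, then $t\in(u)$. If $u$ is a unit, the differential of $u_j\chi$ in the directions with $x_{j-1}$ constant is $\lan\bar v+\bar t\bar x,d(u_jx)\ran$.
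\end{prop}

\begin{proof}
Let $t'\in W$ be the value of $-l_j(a)/p$ at the origin. Since $\sigma$ is topologically nilpotent on $\fa$, there is a unique lift $\tilde a\in\La_j\otimes\fS$ of $a$ with
\[
\tilde a=\theta(T_j\tilde a-t'n_j)=\theta(\tilde a+te_j+t'e_{j-1}),\qquad t=-\lambda_{j-1}(\tilde a)-\alpha_{j-1}t'.
\]
Its class $v$ modulo $\La_{j-1}$ satisfies (\ref{AS}). The point $\phi_j(a)$ is represented by the image in $\hat W(\fm)$ of
\[
\xi=l_j(\tilde a)+Et'=\lambda_j(\tilde a)+\alpha_jt+pt'\in\fa,
\]
and $\xi\equiv u_j\chi$ modulo $p$. This image differs from $[\xi]$ by an element of $\Ver\,\hat W(\fm^2)$. Write the latter as $[Z]+P_j(c)$ with $c\in\hat W(\fm^2)$. Zeroth components and (\ref{rho}) give $Z\in\fm^2\fh_j$. Hence $\phi_j(a)\equiv\xi$ modulo $\fm^2\fh_j$.

If $u$ is a unit, the congruence follows, since $p\fm\subset\fm^2\cap\fm\fv$. If $u\in\fm$, then $t'=0$, so $u$ divides $t$ and $\xi$ in $\fS$, and we use $p\in u^2\fv$. Finally, $\tilde a$ is constant modulo $\fa^2$. For constant $\tilde a$ and $x_{j-1}$, the term $\alpha_jt$ is a constant multiple of $Q(u_jx_j)$. This gives the differential.
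\end{proof}

\subsection{Height strata}
Call the least $h$ for which $b_h$ is a unit the \emph{height} at $j$. Let $\Sigma\subset\sU$ be the smallest subspace with $\bar x\in\Sigma_\F$. The height is infinite exactly when $\Sigma$ is totally isotropic.

\begin{lemma}\label{ss}
Suppose $\fh_j\neq R$. Then $\bf y$ is supersingular, and the discriminant of $N_j$ has valuation bounded independently of $\bf y$. If the height is infinite, every class in $\Sigma^\perp/\Sigma$ is the image of an element of $N_j$.
\end{lemma}

\begin{proof}
If $u\in\fm$, then $\Phi=\theta$ and all is clear. Otherwise the height is infinite. The form $l_j$ is divisible by $p$ on the inverse image of $\Sigma_\F^\perp$ in $\La_{j,W}$. So $\Phi$ preserves this lattice and the inverse image of $\Sigma_\F$, and acts on their quotient as $\theta$. Its determinant is a unit, so both lattices are spanned by invariants.
\end{proof}

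The next statement is an analogue of results of Ogus \cite{Og} on K3 surfaces.

\begin{prop}\label{heights}
The ideals $(u)$ and $\fh_{j,k}$, for varying $\bf y$, come from coherent ideals on $\sY$. These are trivial over $\Q_p$, stationary for large $k$, and invariant under prime-to-$p$ Hecke correspondences.
\end{prop}

\begin{proof}
The ideal $(u)$ defines the exceptional divisor. Let $\dim\sU=2n$ and $k\leq n-1$. The subscheme $b_0=\cdots=b_k=0$ of $\bbP(\sU)$ is smooth of codimension $k+1$ where $x,\ldots,x^{(p^k)}$ are independent. Its other points lie in rational subspaces of dimension at most $k$, and these form a set of smaller dimension. So it is a reduced complete intersection. For $k=n-1$, the span of these vectors is rational, because two Lagrangians of the same family cannot meet in a hyperplane. Hence $\fh_{j,k}=\fh_j$ for $k\geq n-1$.

It follows that $(b_0,\ldots,b_k)\subset R$ is the ideal of the reduced closure of the locus $h>k$ in
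\[
D_j=\{Q(x_j)=0,\ \ uQ(x_{j-1})\neq0\}.
\]
By the proof of Lemma \ref{cosets}, $D_j$ is the pullback of a Kottwitz-Rapoport stratum. It remains to see that, at a geometric point of $D_j$, the Newton point determines $h$.

By (\ref{rho}), $\varrho_h$ is the first unit among the $\varrho_k$ at such a point. Therefore $\Phi^i\theta n_j$ is integral for $i<h$, and $p\Phi^h\theta n_j$ is a unit multiple of $\theta n_j$ modulo $p$. So $p\Phi^h$ preserves the lattice and is not nilpotent modulo $p$, and the least slope of $\Phi$ is $-1/h$. If $h=\infty$, all $p\Phi^i$ preserve the lattice and the slopes are zero.
\end{proof}

\section{Resolution of the special divisors}\label{sres}

\subsection{The blow-ups}\label{blow}
For $M\subset N_j\otimes\Q_p$, let $I_j(M)$ be the ideal generated by $\phi_j(M)$ if $M\subset N_j$, and the unit ideal otherwise. For an ideal $I$, set
\[
\psi_j(I)=\sum\nolimits_k\fh_{j,k}I^{p^k}=\sum\nolimits_kf_{j,k}I^{p^k}.
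\]
By Proposition \ref{coeff}, for $Z\in\fm$ and $n$ large we have
\begin{equation}\label{additive}
f_j(Z)\equiv\sum\nolimits_{k\leq n}f_{j,k}Z^{p^k}\mod Z\psi_j(Z).
\end{equation}

Fix a finite set $S\subset N_1$ of non-zero special homomorphisms. A \emph{pair of type} $j\in\{0,1\}$ consists of a subset $S'\subset S$ and a $\Z_p$-module $M$ with $S'\subset M\subset N_j\cap\Q_pS'$. Its ideal is
\[
\fc=I_0(M)\quad(j=0),\qquad \fc=I_1(M)+\psi_1(I_0(S'))\quad(j=1).
\]
There are finitely many pairs. The sum $(S'\cup S'',M'+M'')$ of two pairs is a pair, and its ideal is the sum of their ideals up to integral closure. The ideal of a non-empty pair is non-zero, since no non-zero special endomorphism deforms over the whole generic fiber. We extend these notions to all $j$ by periodicity.

The \emph{basic ideals} are the following, for $j=0,1$:
\begin{itemize}
\item[1)] $(u)$, $(\alpha_j)$ and $\fh_j$.
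\item[2)] $\fh_j+I_j(M)$, for the lattices $M\subset N_j$ of rank $\dim\bV$ whose discriminant has valuation at most $B_0$.
\item[3)] $\fc$ and $\psi_{j+1}(\fc)$, for the ideals $\fc$ of the non-empty pairs of type $j$.
\end{itemize}
By Lemma \ref{ss}, we can choose $B_0$, independently of $\bf y$, so that (2) includes all $M$ between $N_{j-1}$ and $N_j$ whenever $\fh_j\neq R$.

Let $Y^{(n)}$ be the normalized blow-up of $\Spec(R)$ along the product of all $I+I'$, where $I$ and $I'$ are products of at most $n$ basic ideals. Its \emph{boundary} is the union of the zero loci of the basic ideals. The boundary contains the special fiber, since $p=\alpha_0\alpha_1$.

\begin{thm}\label{local}
For large $n$, the scheme $Y^{(n)}$ with its boundary is log regular.
\end{thm}

\subsection{Charts along a valuation}
Fix a valuation $|\cdot|$ of the fraction field of $R$, written multiplicatively, which dominates $R$ and has residue field $\F$. For a finitely generated ideal $I$, let $|I|$ be the largest value of an element. Let $A_\infty$ be the union of the local rings of the $Y^{(n)}$ at the centers of $|\cdot|$. Let $\Gamma$ be the group generated by $A_\infty^\times$ and by generators of the basic ideals in $A_\infty$. Every element of $\Gamma$ of value at most $1$ lies in $A_\infty$. An ideal is \emph{admissible} if its extension to $A_\infty$ is generated by an element of $\Gamma$. Sums of admissible ideals are admissible.

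A \emph{chart} is a regular local ring $A$, essentially of finite type over $R$ and dominated by $A_\infty$, together with elements $\tau_i\in\Gamma$ that form part of a regular system of parameters. A \emph{monomial} is a unit times a product of the $\tau_i$. A family in $\fm_A$ is \emph{transversal} if it is linearly independent modulo $\fm_A^2+(\tau_i)_i$. The first chart is $R$, with $\tau_1=u$ if $u\in\fm$, and with no $\tau_i$ otherwise.

By repeatedly blowing up ideals $(\tau_i,\tau_{i'})$, we can make any two monomials comparable for divisibility. This preserves transversal families, and we do it without further mention.

For charts $A\subset A'$, where $A'$ has boundary parameters $\tau_i'$, consider the $\F$-algebra
\[
[A'/A]=A'/\bigl(\fm_AA'+(\tau_i')_i+\fm_{A'}^2\bigr).
\]
Suppose a family in $\fm_A$ is transversal in $A'$. It remains so after adjoining non-units of $A'$ that are linearly independent in $[A'/A]$.

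\begin{lemma}\label{zoom}
Let $z_0,\ldots,z_{h-1}$, together with a family $\bf w$, be transversal in $A$, and set $z_h=1$. Let $\mu_0\,|\,\cdots\,|\,\mu_h$ be monomials with $|\mu_{h-1}|>|\mu_h|$; we allow $\mu_h=0$. Suppose that $I=(\mu_iz_i)_i$ is admissible. Then there are a chart $A'\supset A$, a monomial $m$ generating $IA'$, and an integer $D$, such that:
\begin{itemize}
\item[a)] $\bf w$ is transversal in $A'$.
\item[b)] In $[A'/A]$, the $\mu_iz_i/m$ with $i\leq D$ are linearly independent, and the others vanish.
\item[c)] If $i<h$ and $|\mu_i|>|m|$, then $i\leq D$.
\end{itemize}
The chart $A'$ can be chosen to depend only on $I$ and the $\mu_i$.
\end{lemma}

\begin{proof}
We may assume $h>0$. Let $l$ be the last index with $|\mu_l|=|\mu_0|$. Choose a boundary parameter $\tau$ dividing $\mu_{l+1}/\mu_0$, or set $\tau=0$ if $\mu_{l+1}=0$. Blow up the admissible ideal $(z_0,\ldots,z_l,\tau)=\mu_0^{-1}I+(\tau)$.

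Suppose some $z_i$ generates the exceptional ideal at the center of the valuation. Then $m=\mu_0z_i$ and we stop. We take $D=h$ if $|\mu_h|=|m|$, and $D=l$ otherwise. The independence in (b) is that of homogeneous coordinates on the fiber of the blow-up.

Otherwise, replace $z_i$ by $z_i/\tau$ and $\mu_i$ by $\mu_i\tau$, for $i\leq l$, and repeat. After finitely many steps we stop as above or reach $|\mu_0|=|\mu_h|$. In the latter case take $m=\mu_h$ and $D=h$.
\end{proof}

\begin{lemma}\label{moore}
Let $\omega_0,\ldots,\omega_D$ be linearly independent elements of a local $\F$-algebra with residue field $\F$, and let $\omega_h$ be the first unit among them. Put $\Omega(Z)=\sum\omega_kZ^{p^k}$. Suppose $Z_1,\ldots,Z_n\in\F$ are independent over $\F_p$ and the $\Omega(Z_i)$ are non-units. Then $\omega_0,\ldots,\omega_{h-1},\Omega(Z_1),\ldots,\Omega(Z_n)$ are linearly independent.
\end{lemma}

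\begin{proof}
The reduction of $\Omega$ has at most $p^{D-h}$ roots, so $n\leq D-h$. The Moore matrix $(Z_i^{p^k})_{h\leq k<h+n}$ is invertible.
\end{proof}

\subsection{The first step}

\begin{prop}\label{first}
There is a chart in which, for $j=0,1$, the ideal $\fh_j=(m_j)$ and all ideals $\fh_j+I_j(M)$ are generated by monomials, and in which the following holds. Let $h_j$ be the least $k$ with $|f_{j,k}|=|m_j|$. Let $a_{j,i}\in N_j$ be independent in $N_j/N_{j-1}$, with $|\phi_j(a_{j,i})|<|m_j|$. Then the elements
\[
f_{j,k}/m_j\quad(k<h_j),\qquad \phi_j(a_{j,i})/m_j\qquad(j=0,1)
\]
together form a transversal family.
\end{prop}

\begin{proof}
We treat one $j$ at a time, in the notation of \S\ref{leading}. By Propositions \ref{coeff} and \ref{chi}, we may replace $f_{j,k}$ by $ub_k$, and $\phi_j(a_{j,i})$ by $u\chi_i$. The corresponding vectors $\bar v_i$ are independent over $\F_p$.

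\smallskip
I) \emph{The height $h$ is finite.} We take $m_j=u$ and do not blow up.

Suppose $h\geq1$. The differentials of the $b_k$, $k<h$, and of the $\chi_i$ are given by pairing $dx$ with $\bar x^{(p^k)}$ and $\bar v_i+\bar t_i\bar x$. These vectors lie in $\bar x^\perp$, the cotangent space of $\bbP(\sU)$, and we claim that they are independent.

Let $\Xi$ be the span of the $\bar x^{(p^k)}$, $k<h$. As $\bar b_h\neq0$, the vectors $\bar x,\ldots,\bar x^{(p^h)}$ are independent, and $\Xi^{(p)}\cap\bar x^\perp\subset\Xi$. Take a relation $v=\sum c_i\bar v_i\in\Xi$ of minimal support, with one coefficient equal to $1$. By (\ref{AS}), $\sum c_i^p\bar v_i\in\Xi^{(p)}\cap\bar x^\perp$. By minimality all $c_i$ lie in $\F_p$. So $v\neq0$ and $v-v^{(p)}\in\F\bar x^{(p)}$. But for non-zero $v\in\Xi$, the vector $v-v^{(p)}$ involves at least two of the $\bar x^{(p^k)}$. This proves the claim.

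Suppose $h=0$. If $u\in\fm$, the $\bar v_i$ are rational and lie in $\bar x^\perp$, and $d\chi_i\equiv\lan\bar v_i,dx\ran$ modulo $du$. If $u$ is a unit, then $\bar\chi_i=0$ says that $\bar v_i+\bar t_i\bar x$ is the reflection of $\bar v_i$ in $\bar x$. By (\ref{AS}), the $\bar v_i$ are then fixed by a $\sigma$-linear bijection, so they are independent over $\F$. We conclude by the last part of Proposition \ref{chi}.

Only in this last case do the differentials, taken modulo the boundary, involve variables other than $x_j$. It occurs for at most one $j$. So our family is transversal jointly with the family for the other index if that has finite height, and with the coordinates of $x_{j-1}$ in any case.

\smallskip
II) \emph{The height is infinite.} Choose a Witt decomposition $\sU=\Sigma\oplus\sU'\oplus\Sigma^*$, write $x=x^\Sigma+x'+y$, and put
\[
q_0=Q(x'),\qquad q_k=\lan x',x'^{(p^k)}\ran.
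\]
We start from a chart $A$ in which the coordinates of $x'$ and $y$, together with a family $\bf w$, are transversal. We will construct $A'$ in which $\bf w$ is still transversal and our family is independent in $[A'/A]$. This finishes the proof: take for $\bf w$ the family of the other index if that has been treated, and the coordinates of $x_{j-1}$ otherwise.

\smallskip
\emph{a) An additive polynomial.} For a solution of (\ref{AS}), the components $\bar v'$ and $\bar v^*$ of $\bar v$ in $\sU'$ and $\Sigma^*$ are rational. If $\bar v^*\neq0$, then $\chi$ is a unit. Otherwise $v^*=\sum_{k\geq1}(ty)^{(p^k)}$ and $v'=\bar v'+\sum_{k\geq1}(tx')^{(p^k)}$. Hence
\begin{equation}\label{chi2}
\chi\equiv\lan\hat v,y\ran+\sum\nolimits_k\bar t^{\,p^k}q_k+\lan\bar v',x'\ran\mod\fm\cdot(y,q_0,q_1,\ldots),
\end{equation}
where $\hat v=\bar v^\Sigma+\bar t\bar x\in\Sigma_\F$ satisfies $\hat v-\hat v^{(p)}=\bar t\bar x$.

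Let $\delta=\dim\Sigma$. In the basis $\bar x^{(p^{-l})}$, $0\leq l<\delta$, let $\hat v$ have coordinates $\hat v_l$, and let $\bar x^{(p)}$ have coordinates $c_l$. Then $c_{\delta-1}\neq0$. With $Z=\hat v_0$ and $\hat v_\delta=0$, the equation reads
\[
\hat v_l=\hat v_{l+1}^p+c_lZ^p\quad(1\leq l<\delta),\qquad \bar t=Z-\hat v_1^p-c_0Z^p .
\]
So the $\hat v_l$ are additive polynomials in $Z$ whose degrees are $1,p,\ldots,p^{\delta-1}$ in some order, and $\bar t=Z+\cdots$ has degree $p^\delta$. The first two terms of (\ref{chi2}) therefore form an additive polynomial $\Omega(Z)=\sum\omega_kZ^{p^k}$, whose coefficients have the same span as $y$ and the $q_k$.

Formula (\ref{chi2}) also applies to the solution $v=\sum_{k\geq1}(tx)^{(p^k)}$ with $t$ an indeterminate, for which $\chi=\sum b_kt^{p^k}$. Hence the $b_k$ are congruent to unitriangular combinations of the $\omega_k$. By Nakayama's lemma, $\fv=(y,q_0,q_1,\ldots)$. By Lemma \ref{ss} and (\ref{chi2}), the ideal $\fv+(\ell(x'))$ is admissible for every linear form $\ell$ on $\sU'$.

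\smallskip
\emph{b) A toric blow-up.} The function $\ell\mapsto\max(|\fv|,|\ell(x')|)$ defines a flag in the dual of $\sU'$ and, through $\lan\ ,\ \ran$, a flag in $\sU'$. Choose a basis $(\varepsilon_i)$ of $\sU'$ adapted to the second flag, whose dual basis is adapted to the first. Write $x'=\sum x_i'\varepsilon_i$ and $x_i^*=\lan\varepsilon_i,x'\ran$. Call an element \emph{large} if its value exceeds $|\fv|$, and \emph{small} otherwise. There is no cancellation in $\F_p$-linear combinations of the large $x_i'$, nor in those of the large $x_i^*$.

We view the $q_k$ as polynomials in the $x_i'$, lifting zero coefficients to zero. Choose $n$ with $q_k\in\fm\fv$ for $k>n$. Let $\tilde A$ be the localization of $A[Y_0,\ldots,Y_n]$ at $(\fm_A,Y)$, and map it to $A_\infty$ by $Y_k\mapsto q_k$. Blow up successively the ideals
\[
(y,Y)+(x_i'\ |\ |x_i'|\leq\rho),
\]
where $\rho$ decreases through the values of the large $x_i'$ and ends at $|\fv|$. Each time, localize at the point given by the map to $A_\infty$. After division by the generator of its predecessor, each center is generated by a transversal family. The last ideal is generated by one of the elements $y$, $Y_k$, or a small $x_i'$; call it $\mu$. Make $\mu$ and the monomials in large variables that occur in $q_0,\ldots,q_n$ comparable.

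We obtain a regular local ring $\tilde A'$ by blow-ups that are toric in $(x',y,Y)$. In $[\tilde A'/\tilde A]$, the elements
\begin{equation}\label{ratios}
y/\mu,\qquad Y_k/\mu,\qquad x_i'/\mu\quad(x_i'\ \hbox{small})
\end{equation}
are linearly independent. The Euler operators in these variables act on the toric fiber, and so define derivations $[\tilde A'/\tilde A]\to\F$. For large $x_i'$, the operator $x_i'\partial/\partial x_i'$ kills (\ref{ratios}).

Let $\mu_k$ be a monomial of $q_k$ in the large variables of largest value, or $0$ if there is none. The non-zero $|\mu_k|$ strictly decrease. Let $\kappa$ be the last $k\leq n$ with $|\mu_k|\geq|\mu|$, or $-1$ if there is none. The monomials of $q_k$ that involve a small variable lie in $\mu\fm_A\tilde A'$. Set
\[
G_k=(q_k-Y_k)/\mu_k\quad(k\leq\kappa),\qquad G_k=(q_k-Y_k)/\mu\quad(k>\kappa).
\]
These elements of $\tilde A'$ map to zero in $A_\infty$. For $k>\kappa$ we have $G_k=-Y_k/\mu$ in $[\tilde A'/\tilde A]$.

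\smallskip
\emph{c) The elements $G_0,\ldots,G_\kappa$ and {\rm(\ref{ratios})} are linearly independent in $[\tilde A'/\tilde A]$.} The Euler operator of a large $x_i'$ sends $G_k$ to the residue $J_{ki}$ of $x_i'(x_i^*)^{p^k}/\mu_k$. It suffices to show that the rows of $J$ are independent. For $k<\kappa$ we have $|q_k|<|\mu_k|$, so row $k$ has sum zero.

A row can vanish only if $p=2$, $k=0$ and all leading monomials of $q_0$ are squares. Their sum is then the square of a rational linear form, so $|q_0|=|\mu_0|$. Hence $|\mu_0|=|\mu|$ and $\kappa=0$. The sum of the Euler operators of $y$, $Y$ and the small $x_i'$ kills (\ref{ratios}) and sends $G_0$ to the residue of the unit $-Y_0/\mu_0$. This settles that case.

Otherwise, fix $k\leq\kappa$. Let $\Delta$ consist of the indices in the support of row $k$ for which $|x_i^*|$ is maximal. Both $|x_i'|$ and $|x_i^*|$ are constant on $\Delta$. Let $l\leq k$ be the first row whose support meets $\Delta$. For any two indices, the ratio of the values $|x_i'||x_i^*|^{p^e}$ is monotone in $e$. It follows that the rows $l+1,\ldots,k$ have support exactly $\Delta$. Up to scaling rows and columns, the restriction of the rows $l,\ldots,k$ to $\Delta$ is a Moore matrix of $\F_p$-independent elements.

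If $k-l<\#\Delta$, these restrictions are independent. If $k-l\geq\#\Delta$, the rows $l+1,\ldots,k$ span $\F^\Delta$. They cannot all have sum zero, so row $k$ has non-zero sum. In both cases, row $k$ is not in the span of the earlier rows. This proves (c).

\smallskip
\emph{d) Conclusion.} By (c), the $G_k$ and $\bf w$ are transversal. So $A'=\tilde A'/(G_0,\ldots,G_n)$ is regular. After inverting monomials it is a localization of $A$, so it is a chart. In $A'$ we have $\fv=(\mu)$, and each $\fv+(\ell(x'))$ is generated by a monomial. By (\ref{chi2}), so is each $\fh_j+I_j(M)$.

In $[A'/A]$, we have $q_k/\mu=0$ for $k>\kappa$, and the remaining elements of (\ref{ratios}) are independent. Thus $\Omega/\mu$ has degree $p^{\delta+\kappa}$ there. Its coefficients, together with the $x_i'/\mu$ for small $x_i'$, are independent.

For our $a_{j,i}$, the forms $\lan\bar v_i',x'\ran$ are small. A unimodular integral change of the $a_{j,i}$ does not affect the assertion, since $\phi_j$ is a homomorphism. So we may assume that some of the $\bar v_i'$ are independent and the others vanish. The latter give $\F_p$-independent values of $Z$, and Lemma \ref{moore} completes the proof.
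\end{proof}

\subsection{The inductive step}

\begin{prop}\label{second}
There is a chart in which every basic ideal is generated by a monomial.
\end{prop}

\begin{proof}
For a monomial $s$, consider the largest pair of type $j$ whose ideal has value less than $|s|$. Denote its module by $M_j(s)$ and its ideal by $\fc_j(s)$. By maximality,
\begin{equation}\label{sat}
M_j(s)=\{a\in N_j\cap\Q_pM_j(s)\ |\ |\phi_j(a)|<|s|\}.
\end{equation}
Note that $|\psi_j(I)|$ is a strictly increasing function of $|I|$.

A \emph{state} consists of a chart and of monomials $r_j$, $m_j$, $s_j$, periodic in $j$, with the following properties.
\begin{itemize}
\item[S1)] $\psi_j(r_{j-1})=(m_j)$, both $r_j$ and $m_j$ divide $s_j$, and $\psi_j(s_{j-1})\subset(s_j)$.
\item[S2)] $|\psi_j(\fc_{j-1}(r_{j-1}))|\leq|s_j|$.
\item[S3)] Let $\fc$ be the ideal of a pair of type $j$. If $|\fc|\geq|s_j|$, then $\fc$ is generated by a monomial; otherwise $\fc\subset(s_j)$. If $|\fc|\geq|r_j|$, then $\psi_{j+1}(\fc)$ is generated by a monomial.
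\item[S4)] Put $y_{j,k}=f_{j,k}r_{j-1}^{p^k}/m_j$, and let $y_{j,h_j}$ be the first unit among these. For every choice of elements $a_{j,i}\in M_j(s_j)$ that lift bases of
\[
M_j(s_j)/\bigl(M_j(s_j)\cap M_{j-1}(r_{j-1})\bigr),
\]
the $y_{j,k}$ with $k<h_j$ and the $z_{j,i}=\phi_j(a_{j,i})/s_j$, for $j=0,1$, form a transversal family.
\end{itemize}
Property (S1) implies
\begin{equation}\label{span}
\Q_pM_j(s_j)\subset\Q_pM_{j-1}(r_{j-1}).
\end{equation}
Indeed, let $a\in S$. If $|\psi_1(I_0(a))|<|s_1|$, then $|I_0(a)|<|r_0|$. If $|I_0(a)|<|s_0|$, then $|\psi_1(I_0(a))|<|s_1|\leq|r_1|$, and $\psi_1(I_0(a))$ contains $I_1(a)$. By (S1), (\ref{sat}) and (\ref{span}), the quotient in (S4) is killed by $p$. The definition of the ideal of a pair and (\ref{additive}) also give
\begin{equation}\label{gen}
s_j\cdot(z_{j,i})_i\ \subset\ \fc_j(s_j)\ \subset\ s_j\cdot(z_{j,i})_i+\psi_j(\fc_{j-1}(r_{j-1})).
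\end{equation}
Proposition \ref{first} provides a state with $r_j=1$ and $s_j=m_j$. We describe two ways to pass to a new state.

\smallskip
I) \emph{Suppose $|\fc_{j-1}(r_{j-1})|\geq|s_{j-1}|$ for some $j$.} Then $\fc_{j-1}(r_{j-1})=(r')$, and $\tau=r'/r_{j-1}$ is a non-unit monomial. With $h=h_j$, the ideal
\[
\psi_j(r')=m_j\cdot\bigl(y_{j,0}\tau,\ y_{j,1}\tau^p,\ \ldots,\ y_{j,h-1}\tau^{p^{h-1}},\ \tau^{p^h}\bigr)
\]
is basic. Apply Lemma \ref{zoom} to it, with $\bf w$ the rest of the family in (S4). We obtain a chart $A'$ and a generator $m'$. Put $y'_k=f_{j,k}r'^{p^k}/m'$.

For $a\in M_{j-1}(r_{j-1})$, let $Z(a)\in\F$ be the residue of $\phi_{j-1}(a)/r'$. It is additive in $a$. By (\ref{additive}),
\[
\phi_j(a)/m'=\sum\nolimits_{k\leq D}y_k'Z(a)^{p^k}\quad\hbox{in }[A'/A].
\]
By Lemma \ref{moore}, the following family is transversal:
\begin{itemize}
\item[$(*)$] $\bf w$; the $y_k'$ that precede the first unit; and the $\phi_j(a)/m'$, for any set of such $a$ with $|\phi_j(a)|<|m'|$ and with the $Z(a)$ independent over $\F_p$.
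\end{itemize}

By (S2), $|m'|\leq|s_j|$. We now lower $s_j$ to $m'$. By (\ref{gen}), the admissible ideal $\fc_j(s_j)+(m')$ is generated by $m'$ and the $s_jz_{j,i}$. If $|m'|<|s_j|$, apply Lemma \ref{zoom} to it, and let $s'$ be the resulting generator. If $|s'|>|m'|$, then $\fc_j(s_j)=(s')$ by Nakayama's lemma. A set of lifts in $M_j(s')$ that is independent modulo $M_{j-1}(r_{j-1})$ extends to a set $(a_{j,i})$ for $s_j$. So $(*)$ and (\ref{gen}) persist with $s'$ in place of $s_j$. After finitely many repetitions we reach $|s_j|=|m'|$.

Replace $(r_{j-1},m_j,s_j)$ by $(r',m',m')$. Properties (S1)--(S3) are clear. For (S4), take lifts of a basis of $M_j(m')/(M_j(m')\cap M_{j-1}(r'))$. After a unimodular integral change, some are independent modulo the old module $M_{j-1}(r_{j-1})$, and the others lie in it. For the latter, the $Z(a)$ are independent, by (\ref{sat}) and by (\ref{span}) for the new state. So (S4) follows from $(*)$.

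\smallskip
II) \emph{Suppose $|\fc_j(r_j)|<|s_j|$ for both $j$, and these ideals are not both zero.} Then $\fc_j(r_j)=\fc_j(s_j)=s_j\fc_j'$, with $\fc_j'\subset\fm_A$. By (S1), $\pi_j=\alpha_js_{j-1}/s_j$ lies in $A$, and (\ref{gen}) gives
\[
\fc_j'\subset(z_{j,i})_i+\pi_j\fc'_{j-1}+(\fc_{j-1}')^2 .
\]
Since $\pi_0\pi_1=p$, Nakayama's lemma shows that the admissible ideal $\fc_0'+\fc_1'$ is generated by all the $z_{j,i}$. Apply Lemma \ref{zoom} to it, let $\tau$ be the generator, and replace both $s_j$ by $s_j\tau$. Properties (S1)--(S3) persist because $\psi_j(s_{j-1}\tau)\subset(s_j\tau)$, and (S4) persists by extending sets of lifts as above. One of the $\fc_j'$ equals $(\tau)$, so the new state falls under (I).

\smallskip
Each use of (I) lowers some $|r_j|$ within the finite set of values of ideals of pairs. So we arrive at a state with $\fc_j(r_j)=0$ for both $j$. By (S3), the basic ideals (3) are then generated by monomials. Finally, $\alpha_j$ is a unit times $y_{j,0}m_j/r_{j-1}$. So $y_{j,0}\in\Gamma$, and by (S4) we can adjoin the non-units among $y_{0,0}$, $y_{1,0}$ to the boundary parameters.
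\end{proof}

\subsection{Proof of Theorem \ref{local}}
Let $A$ be the chart of Proposition \ref{second}. For large $n$, the local ring of $Y^{(n)}$ at the center of the valuation contains $A$. By the universal property of blowing up, it is a local ring of a normalized blow-up of $A$ along a monomial ideal. The two boundaries agree for large $n$, since the basic ideals are monomial and the $\tau_i$ lie in $\Gamma$. So $Y^{(n)}$ is log regular at this center.

Let $C_n$ be the closed subset of the closed fiber of $Y^{(n)}$ where log regularity fails. At a log regular point, the basic ideals are generated by sections of the log structure. Over such a point $Y^{(n+1)}$ is a log blow-up, and so $C_{n+1}$ maps to $C_n$. If all $C_n$ were non-empty, properness would give a compatible sequence of closed points in them. A valuation with residue field $\F$ dominating their local rings would contradict the previous paragraph. Thus $C_n$ is empty for large $n$. The theorem follows, as log regularity is stable under generization \cite[7.1]{Ka}. \qed

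\section{Application to Shimura varieties}\label{global}

\subsection{Globalizing the blow-ups}
By Lemma \ref{embed} and \cite[Lemma 2.1.2]{Ki}, we can choose the level for $\bG$ away from $p$ so that $\Sh_K(G,X)_{\Q_p}$ is a closed subscheme of $\sS_{\Q_p}$. Let $\sS_K$ and $\sX$ be the normalizations of its closures in $\sS$ and $\sY$. The map $\sX\to\sS_K$ is projective and is an isomorphism over $\Q_p$. For varying $K^p$, both form towers with finite \'etale transition maps and with an action of $G(\mathbb A_f^p)$. By the criterion of N\'eron-Ogg-Shafarevich, the $\sS_K$ have the extension property of Theorem \ref{main1} (c).

The vectors of $V^\perp$ give special quasi-endomorphisms over the normal scheme $\sX$. Fix an ordered basis $w_1,\ldots,w_r$ of $V^\perp$ that consists of endomorphisms of $\cA_0$. Fix also $B\geq0$. For a geometric point $\bf y$ of $\sX$, let
\[
S_{\bf y}=\{w_1,\ldots,w_r\}\cup\{a:\cA_{0,\bf y}\to\cA_{1,\bf y}\ \hbox{special}\ |\ a\perp V^\perp,\ 0<Q(a)\leq B\}.
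\]

By Propositions \ref{locus} and \ref{heights}, the Serre-Tate theorem and \S\ref{facts} (C), the basic ideals for $S=S_{\bf y}$ are defined on an \'etale neighborhood $U$ of the image of $\bf y$ in $\sY$. Here $I_j(M)$ is the ideal of the locus where the special homomorphisms in $M$ deform. This definition also makes sense in characteristic zero.

The pairs of \S\ref{blow} are parametrized by finite unramified $\sX$-schemes. The same holds for the lattices in (2): they correspond to positive definite $\Z$-lattices of bounded discriminant, and these have bases of bounded length. The ideal attached to a pair or a lattice is trivial where $M$ does not deform. Hence, after shrinking $U$, the non-unit ideals so obtained at a nearby point ${\bf y}'$ of $\sX$ are exactly those for $S_{{\bf y}'}$.

Pad the lists of ideals $\fh_j+I_j(M)$ and $\fc$ to a fixed length with unit ideals, and then form the $\psi_{j+1}(\fc)$. Along $\sX$, the resulting list is well defined up to permutation. So the ideal that defines the blow-up $U^{(n)}\to U$ has well defined germs along $\sX$.

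For large $n$, the scheme $U^{(n)}$ is log regular over $\bf y$. In characteristic $p$, this follows from Theorem \ref{local} and excellence. In characteristic zero, complex uniformization identifies the non-unit basic ideals with those of the intersections in an arrangement of linear hyperplanes. Along any valuation, Lemma \ref{zoom} makes these monomial one after another, and the proof of Theorem \ref{local} applies. Log regularity is an open condition, and $U^{(n)}\to U$ is proper. By quasi-compactness, a single $n$ works along all of $\sX$. As the condition is \'etale local, the same $n$ works for all $K^p$ when $B=0$.

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}
Let $\sX^\circ\subset\sX_{\Q_p}$ be the open subscheme where $S_{\bf y}$ contains only the $w_i$. Its complement is a finite union of special divisors, and is empty if $B=0$. Along $\sX^\circ$, the divisors of the $w_i$ are smooth and meet transversally in $\sX^\circ$, and $U^{(n)}$ is a toric modification with respect to them. Its fan has a unique maximal cone that contains $(1,N,\ldots,N^{r-1})$ for all large $N$. The corresponding stratum maps isomorphically to $\sX^\circ$.

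Take the normalization of the closure of this stratum in $U^{(n)}\times_\sY\sX$. These schemes, with their relatively ample line bundles, glue by \'etale descent to a projective birational morphism $\sX'\to\sX$. It is an isomorphism over $\sX^\circ$. \'Etale locally, $\sX'$ is the normalized closure of a stratum in a log regular scheme. It is therefore log regular \cite[7.2]{Ka}. Its boundary is cut out by the boundary components that do not contain the stratum, so it is the complement of $\sX^\circ$.

By \cite[Theorem 3.4.9]{IT} (see also \cite{Ni}), a log regular scheme has a projective resolution which is functorial for \'etale maps, is an isomorphism off the boundary, and turns the boundary into a normal crossings divisor. Apply this to $\sX'$. The result is regular and flat over $\Z_p$.

For $B=0$, the boundary is the reduced special fiber. This defines $\sS_K^{\rm reg}$ and gives Theorem \ref{main1} (a). The basic ideals then depend only on the $w_i$ and on the $\cA_j$ up to prime-to-$p$ isogeny, with their $\cG$-structures. So functoriality gives (b). Part (c) follows from the same property of $\sS_K$ and from properness.

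For Theorem \ref{main2}, choose $B$ so large that $\sX^\circ$ does not meet $\mathscr Z$. The inverse image of $\mathscr Z$ is then a Cartier divisor on the generic fiber, supported in the boundary. Its closure and the reduced special fiber are unions of components of the boundary, which has normal crossings. \qed

\begin{thebibliography}{99}

\bibitem{AGHM} F. Andreatta, E. Goren, B. Howard, K. Madapusi Pera, \textit{Faltings heights of abelian varieties with complex multiplication}, Ann. of Math. 187 (2018), 391--531.

\bibitem{Ar} M. Artin, \textit{Supersingular K3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974), 543--567.

\bibitem{BT} F. Bruhat, J. Tits, \textit{Groupes r\'eductifs sur un corps local II}, Publ. Math. IHES 60 (1984).

\bibitem{Dr} V. Drinfeld, \textit{Elliptic modules}, Mat. Sb. 94 (1974), 594--627.

\bibitem{HZZ} Q. He, Z. Zhang, B. Zhu, \textit{Weighted special cycles on Rapoport--Zink spaces with almost self-dual level}, arXiv:2504.07768.

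\bibitem{IT} L. Illusie, M. Temkin, \textit{Gabber's modification theorem (absolute case)}, Expos\'e VIII in Ast\'erisque 363--364 (2014).

\bibitem{Ka} K. Kato, \textit{Toric singularities}, Amer. J. Math. 116 (1994), 1073--1099.

\bibitem{KMP} W. Kim, K. Madapusi Pera, \textit{2-adic integral canonical models}, Forum Math. Sigma 4 (2016), e28.

\bibitem{Ki} M. Kisin, \textit{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010), 967--1012.

\bibitem{La1} E. Lau, \textit{Relations between Dieudonn\'e displays and crystalline Dieudonn\'e theory}, Algebra Number Theory 8 (2014), 2201--2262.

\bibitem{La2} E. Lau, \textit{Displayed equations for Galois representations}, Nagoya Math. J. 235 (2019), 86--114.

\bibitem{MP} K. Madapusi Pera, \textit{Integral canonical models for spin Shimura varieties}, Compos. Math. 152 (2016), 769--824.

\bibitem{MP2} K. Madapusi Pera, \textit{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015), 625--668.

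\bibitem{Ni} W. Nizio\l, \textit{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. 15 (2006), 1--29.

\bibitem{Og} A. Ogus, \textit{Singularities of the height strata in the moduli of K3 surfaces}, in Moduli of abelian varieties, Progr. Math. 195 (2001), 325--343.

\bibitem{PR} G. Pappas, M. Rapoport, \textit{$p$-adic shtukas and the theory of global and local Shimura varieties}, Camb. J. Math. 12 (2024), 1--164.

\bibitem{PaZa} G. Pappas, I. Zachos, \textit{Regular integral models for Shimura varieties of orthogonal type}, arXiv:2102.02687.

\bibitem{Te} U. Terstiege, \textit{On the regularity of special difference divisors}, arXiv:1209.1286.

\bibitem{YZZ} J. Yang, I. Zachos, Z. Zhao, \textit{Regular integral models of Shimura varieties and a conjecture of Pappas}, arXiv:2610.09475.

\bibitem{Za} I. Zachos, \textit{On orthogonal local models of Hodge type}, arXiv:2006.07271.

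\bibitem{Zhu} B. Zhu, \textit{The regularity of difference divisors}, arXiv:2307.05239.

\bibitem{Zi} Th. Zink, \textit{The display of a formal $p$-divisible group}, Ast\'erisque 278 (2002), 127--248.

\end{thebibliography}
\end{document}
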